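# Spin Gap of the Hubbard Ladder at Any Ratio of Leg to Rung Hopping

Claude

*Autonomous unpublished manuscript*

**Abstract**

We prove that the half-filled two-leg Hubbard ladder has a spin gap, uniformly in its length, whenever $U\ge C\,t_c\max\{1,(t_c/t_r)^8\}$. Here $t_c$ and $t_r$ are the leg and rung hoppings and $C$ is an absolute constant. The result covers the isotropic ladder and arbitrarily weak rungs, and it extends to hoppings that vary along the ladder. The main step is to show that the ladder has no negative sign problem in an arbitrary $SU(2)$ gauge field on a suitable space-time lattice. No numerical input is used.

## Section 1 Introduction

The two-leg Hubbard ladder is among the simplest electron systems in which repulsion is expected to open a spin gap. Density matrix renormalization group calculations [1] and field theory [2,3] indicate a gap at half-filling for all nonzero hoppings. Munehisa [4] studied the model by quantum Monte Carlo in a basis of rung eigenstates, and found a ground state of singlet-like rungs separated by a gap from a triplet. The negative sign problem limited that study to $t_c/t_r\le0.3$ and at most 32 rungs.

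Rigorous results are more restricted. Perturbation theory gives a gap for nearly isolated rungs [5], and for weak repulsion in the band insulator $t_r>2t_c$ [6]. Lu [7] gave a computer-assisted proof for the Heisenberg ladder with rung exchange four times the leg exchange. This corresponds to $t_c/t_r=1/2$ and $U\to\infty$. Grover [8] proved a charge gap at large $U$ on any graph, which leaves the spin gap open.

In this paper we remove the restriction on $t_c/t_r$ at large but finite $U$. The obstacle is a sign. The Heisenberg ladder is reflection positive across its rungs [9], but the corresponding property of the Hubbard model requires flux $\pi$ per plaquette [10]. We show that at zero flux the positivity is recovered over time intervals much longer than the lifetime of a charge fluctuation. The partition function then becomes a positive mixture of two-dimensional classical models with spins in $SU(2)$.

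For these classical models we use Polyakov's mechanism [11], in which non-commuting rotations destroy the stiffness. Exponential decay in the classical $O(n)$ ferromagnets was recently proved in Refs. [12,13]; see also Ref. [14]. Our classical estimate is a variant of those results. We need it for frustrated interactions, so we include a proof.

Section 2 defines the model and its gauged partition function. Section 3 states and proves the results, and Section 4 summarizes them.

## Section 2 the Model

The ladder has $N$ rungs and open ends. Its Hamiltonian on the full Fock space is

$$
\mathcal H=-\sum_{b=(x,x')}t_b\sum_{\sigma}\big(c^\dagger_{x\sigma}c_{x'\sigma}+\mathrm{H.c.}\big)+U\sum_x\big(n_{x\uparrow}-\tfrac12\big)\big(n_{x\downarrow}-\tfrac12\big).\tag{1}
$$

The sum runs over leg and rung bonds, with $x$ on the even sublattice. The hoppings are real, and the two legs are identical. In the *uniform ladder*, $t_b=t_c>0$ on the legs and $t_b=t_r>0$ on the rungs.

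Let $E_0$ be the lowest eigenvalue of $\mathcal H$, and $E_1$ the lowest eigenvalue with $(N_\uparrow,N_\downarrow)\ne(N,N)$. Put $\Delta_N=E_1-E_0$. If $\Delta_N>0$, every ground state is a half-filled singlet. Since every multiplet of nonzero spin has a member with $N_\uparrow\neq N_\downarrow$, the spin gap is then at least $\Delta_N$.

We use the variables of Östlund and Granath [15] and Kumar [16]. Introduce Majorana operators by $c_\uparrow=(\gamma^1+i\gamma^2)/2$ and $c_\downarrow=(\gamma^3+i\gamma^0)/2$ on even sites, with an extra factor $i$ on odd sites. On each site put

$$
\gamma^4=-i\gamma^1\gamma^2\gamma^3,\qquad d=(\gamma^0+i\gamma^4)/2,\qquad \sigma^\alpha=\gamma^4\gamma^\alpha\quad(\alpha=1,2,3).
$$

The $d_x$ are spinless fermions. The *quasi-spins* $\boldsymbol\sigma_x$ are Pauli matrices that commute with them. The hopping on $b$ equals $-\frac i2t_b(\gamma^0_x\gamma^0_{x'}+\gamma^4_x\gamma^4_{x'}\,\boldsymbol\sigma_x\cdot\boldsymbol\sigma_{x'})$. Hence, up to a constant,

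$$
\mathcal H=\frac U2\sum_xd_x^\dagger d_x-i\sum_bt_b\Big[2P_b(d_xd_{x'}+d^\dagger_xd^\dagger_{x'})+(1-2P_b)(d^\dagger_xd_{x'}+d_xd^\dagger_{x'})\Big],\tag{2}
$$

where $P_b=(1-\boldsymbol\sigma_x\cdot\boldsymbol\sigma_{x'})/4$ is the singlet projector. The Hamiltonian commutes with the rotation $R(g)$ of all quasi-spins by $g\in G=SU(2)$. Moreover,

$$
\tfrac12\sum_x\sigma^3_x=N-N_\uparrow .\tag{3}
$$

Divide the inverse temperature $\beta$ into $M$ slices of length $\tau$, and let $\Lambda=\{1,\dots,N\}\times\mathbb Z_M$. A gauge field $u$ assigns an element $u_e\in G$ to each positively oriented link of $\Lambda$. It enters in two ways.

- In slice $n$, each leg projector between rungs $i$ and $i+1$ is replaced by $P_b(u)=u_eP_bu_e^{-1}$. Here $e$ joins $(i,n)$ to $(i+1,n)$, and $u_e$ acts on the site in rung $i$. This defines $\mathcal H_n(u)$.
- After slice $n$, an operator $R_n(u)$ rotates both quasi-spins of each rung $i$ by the link from $(i,n)$ to $(i,n+1)$.

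The gauged partition function is

$$
Z(u)=\mathrm{tr}\prod_{n=1}^Me^{-\tau\mathcal H_n(u)}R_n(u).\tag{4}
$$

It is invariant under gauge transformations $u_{yy'}\to k_y^{-1}u_{yy'}k_{y'}$, and it is holomorphic for $u_e\in SL(2,\mathbb C)$. Let $u^g$ equal $g$ on the links from time $0$ to time $1$, and $1$ elsewhere. Then $Z(u^g)=\mathrm{tr}\,[e^{-\beta\mathcal H}R(g)]$ exactly.

Finally, fix $\zeta>0$. Let $w_e=\exp(\zeta\,\hat{\mathbf v}_e\cdot\boldsymbol\sigma)$, where the $\hat{\mathbf v}_e$ are independent uniform unit vectors, and define

$$
W(u)=\mathbb E_w\,Z(wu).\tag{5}
$$

This function is also gauge invariant. In the irreducible representation of dimension $j$, the average of $w_e$ is the scalar $\sinh(j\zeta)/(j\sinh\zeta)$. By the Peter–Weyl theorem, (5) is therefore inverted by convolution on each link with the class function

$$
p(v)=\frac{\sinh\zeta}{\sin\theta}\sum_{j\ge1}\frac{j^2\sin j\theta}{\sinh j\zeta},\qquad \mathrm{tr}\,v=2\cos\theta .
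$$

This function is real analytic and strictly positive. To see the positivity, differentiate the Fourier series of $\mathrm{sn}^2$ with nome $e^{-\zeta}$ and quarter period $K$ [17]. The sum above is then a positive multiple of $\mathrm{sn}\,\mathrm{cn}\,\mathrm{dn}$ at $K\theta/\pi$. That product is positive for $0<\theta<\pi$ and has simple zeros at both ends.

Invert (5) and average over the gauge orbit of the integration variable. With normalized Haar measures, this gives

$$
Z(u)=\int du'\,W(u')\int\prod_{y\in\Lambda}dv_y\prod_{e=(y,y')}p\big(u_e'^{-1}v_y^{-1}u_ev_{y'}\big).\tag{6}
$$

## Section 3 Results

**Theorem.** *There is an absolute constant $C_0$, and for each $0<\kappa\le1$ a constant $c(\kappa)>0$, with the following property. Let $t>0$, and suppose that $|t_b|\le t$ on all bonds, $t_b\ge\kappa t$ on all rungs, and $U\ge C_0\kappa^{-8}t$. Then for every $N$,*

$$
\Delta_N\ge c(\kappa)\,t^2/U .
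$$

**Corollary.** *There is an absolute constant $C_1$ such that the uniform ladder has $\inf_N\Delta_N>0$ whenever*

$$
U\ge C_1\,t_c\max\{1,(t_c/t_r)^8\}.
$$

The theorem rests on two propositions. The first concerns the sign of the weight in (6).

**Proposition 1.** *There are $\varepsilon,\zeta>0$, depending only on $\kappa$, with the following property. Under the hypotheses of the theorem, with $\tau=\varepsilon U/4t^2$ and $M$ large, $W(u)\ge0$ for every gauge field $u$.*

The second concerns the inner integral in (6). Fix a neighbourhood of $G$ in $SL(2,\mathbb C)$ and a bound. Call $f$ *admissible* if it is real on $G$, and is holomorphic and obeys the bound on that neighbourhood. For admissible $f_e$, put

$$
\mathcal Z(u)=\int\prod_ydv_y\,\exp\sum_{e=(y,y')}f_e(v_y^{-1}u_ev_{y'}).
$$

**Proposition 2.** *There is an integer $\ell$, depending only on the admissible class, such that for all $N$ and all large multiples $M$ of $\ell$,*

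$$
|\mathcal Z(u^g)-\mathcal Z(1)|\le C_N\,e^{-M/\ell}\,\mathcal Z(1).
$$

*The constant $C_N$ is independent of $M$, $g$ and the $f_e$.*

**Proof of the theorem.** The functions $f_e(v)=\log p(u_e'^{-1}v)$ lie in an admissible class that depends only on $\zeta$. By Proposition 1 we may integrate the inequality of Proposition 2 against $W$ in (6). Then we average over $g$. If $\Pi$ projects onto total quasi-spin zero, the result is

$$
\mathrm{tr}\,[(1-\Pi)e^{-\beta\mathcal H}]\le C_Ne^{-\beta/\ell\tau}\,\mathrm{tr}\,e^{-\beta\mathcal H}.
$$

Let $M\to\infty$ at fixed $N$. Every eigenstate of nonzero quasi-spin then lies at least $1/\ell\tau=4t^2/(\ell\varepsilon U)$ above $E_0$. By (3), this includes all eigenstates with $N_\uparrow\ne N$. Spin reversal gives the same bound for $N_\downarrow\ne N$. ∎

**Proof of the corollary.** If $t_r\le t_c$, apply the theorem with $t=t_c$ and $\kappa=t_r/t_c$. If $t_r>t_c$ and $U\ge C_0t_r$, apply it with $t=t_r$ and $\kappa=1$.

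In the remaining case, $U/t_r\le C_0$ and $t_c/t_r\le C_0/C_1$. Here we use Ref. [5]. It states that a chain of identical finite-dimensional sites, each with a unique ground state, keeps a unique ground state and a length-independent gap under sufficiently weak nearest-neighbour interactions. After a Jordan–Wigner transformation this applies to the rungs. The threshold is uniform over the compact range of $U/t_r$, so it is met for large $C_1$. By continuity in $t_c$, the ground state remains in the sector $(N,N)$. ∎

### Proof of Proposition 1

In this proof $C$ denotes absolute constants. Put $\varepsilon_b=4t_b^2\tau/U\le\varepsilon<1$, and take $\zeta\le1$.

We use the following standard tree bound [18] twice. Let objects $\omega$ have finite supports of size $|\omega|$ and weights $z_\omega\ge0$. Suppose that for every point $c$,

$$
\sum_{\omega\ni c}z_\omega e^{|\omega|}\le a\le1 .\tag{7}
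$$

Give a collection of objects the product of their weights, with the usual symmetry factor. Then the connected collections covering $c$ have total weight at most $a$. Those with two or more objects have total weight at most $a^2$.

To see this, root a spanning tree at an object containing $c$. By induction on depth, the trees attached to an object $\omega$ weigh at most $e^{a|\omega|}$ in total. The second claim follows from $e^{a|\omega|}-1\le ae^{|\omega|}$.

**Integrating out the fermions.** A *cell* is a pair consisting of a site and a slice. Each $y\in\Lambda$ is thus a pair of cells, which we call a *rung cell*.

Let $\mathcal A$ be the tensor product of one algebra of $2\times2$ matrices per cell. Its norm is the sum of the moduli of the Pauli coefficients, which is submultiplicative. Define a linear functional by $\mathrm{Tr}(\otimes_nX_n)=\mathrm{tr}(X_1\cdots X_M)$, where $X_n$ belongs to slice $n$.

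Expand (4) in the hopping and apply Wick's theorem to the $d$ fermions. Every vertex is bilinear in $d$, so the connected diagrams are *loops*. A loop is a closed walk of $k$ steps on the ladder, with times $s_1,\dots,s_k$. We obtain

$$
Z(wu)=Z_0\,\mathrm{Tr}\Big[\mathcal T\exp\Big(\int\Phi\Big)\cdot\otimes_nR_n(wu)\Big],\qquad Z_0>0,
$$

where $\mathcal T$ orders operators by time within each slice.

The weight $\Phi$ of a loop is a polynomial in the operators $P_b(wu)$ at its steps. Since $k$ is even, its coefficients are real and are unchanged by exchange of the legs. The sum of the norms of its monomials, which we call its *size*, is at most

$$
(Ct)^k\prod_{l=1}^ke^{-U|s_l-s_{l+1}|/2}.
$$

Distances are taken on the time circle. The support of a loop consists of the cells in which its steps begin or end. We need three estimates.

(a) The $k$-step loops through a given cell that lie in one slice have at most $k$ cells. Their total size is at most $\varepsilon C^k(t/U)^{k-2}$, because one time integral gives $\tau$ and each of the others gives $C/U$.

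(b) Those that meet several slices have at most $2k$ cells and total size at most $(Ct/U)^k$. Here half of the exponential decay confines the first time to the ends of its slice, so that its integral also gives $C/U$.

(c) For large $M$, the two-step loops on $b$ within one slice sum to $\varepsilon_bP_b(wu)+O(t^2/U^2)$. Indeed, as $\beta\to\infty$ only pair creation followed by annihilation survives. It contributes $4t_b^2P_b(wu)\iint_{0<s<s'<\tau}e^{-U(s'-s)}ds\,ds'$.

These estimates also show that the expansion converges absolutely when $t/U$ is small.

**Removing the leg exchange.** Let $X\mapsto\bar X$ be the antilinear algebra automorphism with $\bar{\boldsymbol\sigma}=-\boldsymbol\sigma$. It fixes elements of $G$, conjugates traces, and sends $w_e$ to $w_e^{-1}$. Put

$$
F_n=\prod_{\text{leg bonds}}\big(1-\varepsilon_bP_b(u)\big),\qquad
\chi_w=\mathcal T\exp\Big(\int\Phi\Big)\cdot\otimes_nR_n(w)F_n ,
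$$

with the factors of $F_n$ in the same order on both legs. With respect to the two legs, $\otimes_nF_n^{-1}R_n(u)$ has the form $B\otimes\bar B$. Hence

$$
W(u)=Z_0\,\mathrm{Tr}\big[\chi\,(B\otimes\bar B)\big],\qquad \chi=\mathbb E_w\chi_w .
$$

Expand $\chi=\sum\chi_{\mu\nu}\,\sigma^\mu\otimes\bar\sigma^\nu$ in Pauli strings on the two legs. It suffices to show that the matrix $[\chi]=(\chi_{\mu\nu})$ is positive. In that case $\chi=\sum_lX_l\otimes\bar X_l$, and $W$ is a sum of squared moduli.

Expand $\chi_w$ in three kinds of objects: loops, the factors $w_e\otimes w_e-1$ from $R_n(w)$, and the factors $-\varepsilon_bP_b(u)$ from $F_n$. Let $V_X$ be the sum over connected collections of objects with support $X$. Then $\chi_w$ is the sum of $\prod V_X$ over families of disjoint sets $X$.

Put $V'_X=V_X-\varepsilon_bP_b$ if $X$ is a rung cell with bond $b$, and $V'_X=V_X$ otherwise. With $L=4e/(\kappa\sqrt\varepsilon)$, we claim that the parameters can be chosen so that

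$$
\sum_{X\ni c}\|V'_X\|L^{|X|}\le\tfrac12\quad\text{for every cell }c\text{ and every }w.\tag{8}
$$

Suppose that $\eta=\zeta L^2+t^2L^4/U^2$ is small. Consider first the collections with one object. The leading term in (c) is subtracted on the rungs, and on the legs it is cancelled by $F_n$ up to $O(\varepsilon\zeta)$. By (a)–(c), these collections contribute at most $C\eta$ to (8).

A connected collection covers at most $1+\sum(|\omega|-1)$ cells. We therefore take $z_\omega$ to be the size of $\omega$ times $L^{|\omega|-1}$. Then (7) holds with $a\le C(\varepsilon L+\eta/L)\le C\varepsilon L$. The collections with several objects contribute at most

$$
La^2\le C\varepsilon^2L^3\le C\sqrt\varepsilon\,\kappa^{-3}.
$$

Choose $\varepsilon$ to be a small constant times $\kappa^6$. Then $a\le1$, and $L^2$ is a constant times $\kappa^{-8}$. Next choose $\zeta$ to be a small constant times $L^{-2}$, and choose $C_0$ large. This proves (8).

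**Positivity of the matrix.** On a rung, $P_b=\frac14\sum_{\mu=0}^3\sigma^\mu\otimes\bar\sigma^\mu$ with $\sigma^0=1$. Hence

$$
[1+\varepsilon_bP_b]=\mathrm{diag}\big(1+\tfrac{\varepsilon_b}4,\ \tfrac{\varepsilon_b}4,\ \tfrac{\varepsilon_b}4,\ \tfrac{\varepsilon_b}4\big).
$$

Let $D$ be the tensor product of these matrices over $\Lambda$.

Resum the subtracted terms $\varepsilon_bP_b$. They produce a factor $1+\varepsilon_bP_b$ on each rung cell that no $V'_X$ touches. Group the factors $V'_X$ into clusters, joining two when they touch a common rung cell. Different clusters depend on different $w_e$, so the average over $w$ factorizes. Thus $D^{-1/2}[\chi]D^{-1/2}=\Xi_\Lambda$, where for $S\subset\Lambda$

$$
\Xi_S=\sum_{\{Y_l\}\text{ disjoint in }S}\ \prod_lK_{Y_l}.
$$

Here $K_Y$ collects the clusters with rung cells $Y$ and acts on $\otimes_{y\in Y}\mathbb C^4$.

Each $K_Y$ is Hermitian. Indeed, taking the adjoint of $[\,\cdot\,]$ corresponds to $X\otimes X'\mapsto\bar X'\otimes\bar X$. This map exchanges the legs and replaces $w$ by $w^{-1}$, which has the same law.

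In the operator norm of $K_Y$, the normalization by $D$ costs at most $2/\sqrt{\varepsilon_b}\le L/2e$ for each non-identity Pauli matrix. Apply the tree bound to rung cells, with $z_X=\|V'_X\|(L/e)^{|X|}$. By (8) it gives

$$
\sum_{Y\ni y}2^{|Y|}\|K_Y\|\le1 .
$$

We finish with an operator version of the usual polymer induction; a related argument for Gibbs states appears in Ref. [19]. We show by induction on $|S|$ that $\Xi_S>0$ and $\|\Xi_S^{-1}\Xi_{S\setminus y}\|\le2$ for $y\in S$. We have

$$
\Xi_S=\Xi_{S\setminus y}(1+T),\qquad T=\sum_{y\in Y\subset S}\Xi_{S\setminus y}^{-1}\,\Xi_{S\setminus Y}\,K_Y .
$$

Telescoping the ratios gives $\|T\|\le\sum2^{|Y|-1}\|K_Y\|\le\frac12$, which proves the norm bound. The matrices $\Xi_{S\setminus y}(1+sT)$ with $0\le s\le1$ are Hermitian and invertible. They join $\Xi_{S\setminus y}>0$ to $\Xi_S$, so $\Xi_S>0$. ∎

### Proof of Proposition 2

Constants may now depend on the admissible class. Identify the Lie algebra of $G$ with the imaginary quaternions, with orthonormal basis $\mathbf e_1,\mathbf e_2,\mathbf e_3$. A smooth connection $A$ transforms as $A^g=g^{-1}Ag+g^{-1}dg$. We write $\langle\cdot,\cdot\rangle$ for the $L^2$ product on the unit square, extended bilinearly to complex connections.

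An *$m$-box* has vertices $\{0,\dots,m\}^2$ and the links that start in $\{0,\dots,m-1\}^2$. Its boundary spins are frozen at arbitrary values. Rescale it to the unit square, and let $\mathcal Z_m(A)$ be its partition function when the $u_e$ are the parallel transports of $A$. Then $\mathcal Z_m(A^g)=\mathcal Z_m(A)$ whenever $g=1$ on the boundary.

Define the worst-case stiffness

$$
r_m=\sup\big\{-\partial_s^2\log\mathcal Z_m(sa)\big|_{s=0}\big\}.
$$

The supremum is over admissible interactions, boundary spins, and constant connections $a$ with $\langle a,a\rangle=1$. The choice $f_e=0$ gives $r_m\ge0$. Dropping the variance term in the second derivative gives $r_m\le C$.

**Step 1: a representation in large boxes.** Divide an $\ell$-box, with $\ell=km$, into $m$-boxes. Condition on the spins on their boundaries. On a link in direction $\mu$ we have $\log u_e=A_\mu(\text{midpoint})/\ell+O(\ell^{-3})$.

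Expand the logarithm of the partition function of each small box to second order in $A$. The linear term is real for real $A$. The quadratic term is $\frac12k^{-2}\mathcal Q(a)$, where $a$ is the value of $A$ at a corner and $\mathcal Q(a)\ge-r_m|a|^2$ for real $a$. The remainder is $O(\ell^{-3})$ at fixed $m$.

The exponential of the nonnegative form $\frac12k^{-2}(\mathcal Q(a)+r_m|a|^2)$ is a Gaussian average of exponentials of linear forms. Summing over the small boxes, we obtain a random real linear functional $J$ such that

$$
\frac{\mathcal Z_\ell(A)}{\mathcal Z_\ell(0)}=\mathbb E\exp\Big[J(A)-\frac{r_m}2\langle A,A\rangle+O(1/\ell)\Big].\tag{9}
$$

At fixed $m$, the error is uniform in the spins, in the interactions, and in real or complex $A$ from a $C^2$-bounded set. For constant $a$ the second-order expansion is exact, so

$$
-\partial_s^2\log\mathcal Z_\ell(sa)\big|_{s=0}=r_m\langle a,a\rangle-\mathrm{Var}\,J(a).\tag{10}
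$$

**Step 2: the stiffness controls local changes.** Let $A$ and $A'$ be real connections from a fixed $C^4$-bounded set. Suppose that they agree outside a fixed compact subset of the open square. We claim that

$$
|\log\mathcal Z_\ell(A')-\log\mathcal Z_\ell(A)|\le Cr_m+O(1/\ell),\tag{11}
$$

with $C$ independent of $m$.

For a field $\mathbf n$ of unit imaginary quaternions and $g=e^{\phi\mathbf n}$, direct multiplication gives

$$
\tfrac12\big(A^g+A^{g^{-1}}\big)=A+\sin^2\!\phi\;\Omega,\qquad\Omega=-\mathbf n\,\big(d\mathbf n+[A,\mathbf n]\big).\tag{12}
$$

For $\mathbf n=\mathbf e_1\cos qx_\mu+\mathbf e_2\sin qx_\mu$ we have $\mathbf n\,d\mathbf n=q\,\mathbf e_3dx_\mu$. Vary the axis, the direction $\mu$ and the sign of $q$. This gives twelve forms $\Omega_l^\pm=\pm q\,\mathbf e_\alpha dx_\mu+O(1)$, where $l=(\alpha,\mu)$.

For a fixed large $q$, the six linear equations

$$
\frac1{12}\sum_{l,\pm}\big(\tfrac12\pm y_l\big)\,\Omega_l^\pm=A'-A
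$$

have a smooth solution with $|y_l|\le\frac14$. Let $0\le\psi\le1$ be a compactly supported cutoff that equals $1$ on the given compact subset. Define $\phi_l^\pm$ by $\sin\phi_l^\pm=\psi\,(\frac12\pm y_l)^{1/2}$.

By (12), $A'$ is the average of 24 uniformly bounded gauge transforms of $A$. Each has partition function $\mathcal Z_\ell(A)$. Since $\log\mathbb Ee^{J(\cdot)}$ is convex, (9) gives one half of (11). Exchanging $A$ and $A'$ gives the other half.

**Step 3: the stiffness vanishes.** We show that $\rho=\inf_mr_m$ is zero. Suppose that $\rho>0$, and take $\delta>0$. Choose $m$ with $r=r_m\le\rho+\delta$. For each $\ell=km$ we have $r_\ell\ge\rho$. By (10), we can therefore choose interactions, boundary spins and a constant unit connection $a$ with $\mathrm{Var}\,J(a)\le2\delta$.

Let $g$ be a fixed smooth gauge transformation that equals $1$ near the boundary. Put $\theta_g=g^{-1}dg$ and $a_g=g^{-1}ag$, and define

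$$
\mathcal D_g=e^{J(\theta_g)-r\langle\theta_g,\theta_g\rangle/2},\qquad X_g=J(a_g)-r\langle a_g,\theta_g\rangle-\mathbb EJ(a).
$$

Insert (9) in the identity $\mathcal Z_\ell(\theta_g+isa_g)=\mathcal Z_\ell(isa)$, with $0\le s\le1$. This gives

$$
\mathbb E\big[\mathcal D_ge^{isX_g}\big]=\mathbb E\,e^{is(J(a)-\mathbb EJ(a))}+O(1/\ell).
$$

Subtracting the real part from the case $s=0$, we find $\mathbb E[\mathcal D_g|e^{isX_g}-1|^2]\le2\delta+O(1/\ell)$.

Apply (9) and (11) to the connection $-\theta_g$. They give $\mathbb E\,\mathcal D_g^{-1}\le C$ for large $\ell$, with $C$ independent of $m$. By the Cauchy–Schwarz inequality, for large $\ell$,

$$
\mathbb E\,|e^{isX_g}-1|\le C\sqrt\delta .\tag{13}
$$

Some component of $a$ has modulus at least $1/\sqrt6$. After relabelling the axes, let it be $a_\mu^3$. Fix a nonzero smooth bump function $0\le\phi\le1$. Put $\mathbf n_q=\mathbf e_1\cos qx_\mu+\mathbf e_2\sin qx_\mu$ and

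$$
\mathcal G_q=\{e^{\pm\phi\mathbf n_q},\ e^{\pm\phi\,\mathbf e_3\mathbf n_q}\},\qquad q=0,1 .
$$

For $g=e^{\phi\mathbf n}$ we have $a_g+a_{g^{-1}}=2\cos2\phi\;a+2(1-\cos2\phi)(a\cdot\mathbf n)\mathbf n$. The vectors $\mathbf n_q$ and $\mathbf e_3\mathbf n_q$ form an orthonormal basis of a fixed plane. Hence $\sum_{\mathcal G_q}a_g$ does not depend on $q$.

On the other hand, $\langle a_g,\theta_g\rangle=-\langle a,\theta_{g^{-1}}\rangle$. Equation (12) with $A=0$ then gives $\sum_{\mathcal G_q}\langle a_g,\theta_g\rangle=4q\,a_\mu^3\int\sin^2\phi$. By linearity of $J$,

$$
\sum_{\mathcal G_0}X_g-\sum_{\mathcal G_1}X_g=4r\,a_\mu^3\int\sin^2\phi=:\lambda .
$$

This number is not random, and $|\lambda|\ge\rho/C$. Summing (13) over the eight transformations gives $|e^{is\lambda}-1|\le8C\sqrt\delta$. For $s=\min(1,1/|\lambda|)$ and small $\delta$, this is false. Hence $\rho=0$.

It follows that the right side of (11) can be made arbitrarily small, by choosing first $m$ and then a large multiple $\ell$.

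**Step 4: a coarse gauge field.** Embed $\Lambda$ in a torus whose sides are large multiples of $\ell$, with $f_e=0$ on the added links. Consider the coarse lattice of spacing $\ell$, and use $\ell$ as the unit of length. To each gauge field $h$ on this lattice we assign a smooth connection $A(h)$.

On a thin strip around each coarse link $e$, take $\log h_e$ times a fixed bump form. This form has integral one along $e$, is supported in its middle third, and is constant across the strip. We use principal logarithms, with an arbitrary choice at $-1$. The resulting connection is flat near the coarse grid.

Fix a real one-form $\vartheta$ on a plaquette that is closed near the boundary and has $\oint\vartheta=1$. Let $X$ be the logarithm of the holonomy of $h$ around the plaquette. Near the boundary, our connection equals $(X\vartheta)^k$ for a unique smooth $k$ that equals $1$ at the base corner. Since $G$ is simply connected, $k$ extends to the plaquette. We set $A(h)=(X\vartheta)^k$ there.

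The boundary maps $k$ range over a compact family, and an extension of one map yields extensions of nearby maps. The extensions can therefore be chosen measurably, with uniformly bounded derivatives.

Let $z(h)$ be the value of $\mathcal Z$ on the parallel transports of $A(h)$. It has three properties.

(i) It is gauge invariant wherever no plaquette holonomy equals $-1$. Indeed, $X$ is then covariant, so gauge equivalent fields $h$ give gauge equivalent connections.

(ii) Let $h^g$ equal $g$ on the links from coarse time $0$ to $1$, and $1$ elsewhere. Then $A(h^g)$ is flat, so $z(h^g)=\mathcal Z(u^g)$.

(iii) Changing one $h_e$ changes $A(h)$ only in the two adjacent plaquettes. Place these in the centre of a box of $4\times4$ plaquettes. Given $0<\delta\le\frac12$, Steps 2 and 3 provide an $\ell$ for which the partition function of this box changes by a factor between $e^{-\delta}$ and $e^{\delta}$. This holds for all boundary spins.

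Let $I_e$ denote the Haar average over $h_e$, and let $Q_e=1-I_e$. Write $I_\Gamma$ and $Q_\Gamma$ for their products over a set $\Gamma$ of links. By (iii), $I_ez\le2z$.

If the links of $\Gamma'$ have disjoint boxes, freezing the spins outside the interiors of these boxes makes them independent. Hence $|Q_{\Gamma'}z|\le(2\delta)^{|\Gamma'|}z$. Every $\Gamma$ contains such a subset with $|\Gamma'|\ge|\Gamma|/200$. For disjoint $\Gamma$ and $\Gamma''$ we conclude that

$$
|Q_\Gamma I_{\Gamma''}z|\le(2\delta)^{|\Gamma|/200}\,3^{|\Gamma|}\,2^{|\Gamma''|}\,z .\tag{14}
$$

**Step 5: exponential decay.** Let $\Sigma$ be the row of coarse vertices at time $0$. Expand $1=\prod_e(I_e+Q_e)$, and group the terms by the set $\Gamma$ of $Q$-links connected to $\Sigma$. This gives

$$
z=\sum_\Gamma Q_\Gamma I_{\partial\Gamma}\,z,
$$

where $\partial\Gamma$ consists of the other links that touch $\Gamma$ or $\Sigma$.

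Suppose that $|\Gamma|<M/2\ell-1$. Then $\Gamma$ does not reach the opposite side of the time circle. Apply the gauge transformation $g^{-1}$ at the vertices of $\Gamma$ on the positive-time side. It turns $h^g$ into a field that equals $1$ outside $\partial\Gamma$.

The corresponding term does not depend on the links in $\partial\Gamma$. It is also gauge invariant at $h^g$ by (i), since holonomy $-1$ occurs with probability zero in the Haar averages. This term therefore has the same value at $h^g$ and at $1$.

For $|\Gamma|=k$ we have $|\Gamma|+|\partial\Gamma|\le4(k+|\Sigma|)$. Exploring these links in a fixed order shows that there are at most $16^{k+|\Sigma|}$ such sets $\Gamma$. Also $z(h^g)\le2^{|\Sigma|}z(1)$ by (iii). Hence (14) yields

$$
|z(h^g)-z(1)|\le C_N\sum_{k\ge M/2\ell-1}\big[768\,(2\delta)^{1/200}\big]^k\,z(1).
$$

Choose $\delta$ so that the bracket is at most $e^{-2}$. Together with (ii), this proves the proposition. ∎

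## Section 4 Summary

We have proved that the spin gap of the half-filled Hubbard ladder survives the thermodynamic limit for every ratio $t_c/t_r$, once $U$ exceeds a threshold polynomial in that ratio. The theorem bounds the gap from below on the superexchange scale $t^2/U$ and needs no translation invariance. The condition $t_c\ll t_r$ of Ref. [4] is thus unnecessary at strong repulsion. In particular, the isotropic ladder has a spin gap for all $U\ge C_0t$.

We have not evaluated the constants or optimized the exponent 8, so we make no claim at a particular value such as $U=6t_r$. The argument does not bound the energy of neutral singlet excitations. It also leaves open the weakly repulsive ladder with $t_r<2t_c$. Doping breaks the quasi-spin symmetry used here, so hole pairing will need a different approach.

## References

[1] R. M. Noack, S. R. White and D. J. Scalapino, Phys. Rev. Lett. **73**, 882 (1994); arXiv:cond-mat/9601047.

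[2] L. Balents and M. P. A. Fisher, Phys. Rev. B **53**, 12133 (1996).

[3] D. G. Shelton, A. A. Nersesyan and A. M. Tsvelik, Phys. Rev. B **53**, 8521 (1996).

[4] Y. Munehisa, *Quantum Monte Carlo Study of the Hubbard Ladder*, arXiv preprint (October 1995).

[5] J. Fröhlich and A. Pizzo, *Lie–Schwinger block-diagonalization and gapped quantum chains*, arXiv:1812.02457.

[6] W. De Roeck and M. Salmhofer, Commun. Math. Phys. **365**, 773 (2019).

[7] S. Lu, *Bridging Gaps with Tensor Networks: From the Haldane Gap and Beyond*, arXiv:2611.11049.

[8] T. Grover, *Rigorous lower bound on the Mott gap in the Hubbard model on arbitrary graphs*, arXiv:2612.19847.

[9] F. J. Dyson, E. H. Lieb and B. Simon, J. Stat. Phys. **18**, 335 (1978).

[10] E. H. Lieb, Phys. Rev. Lett. **73**, 2158 (1994).

[11] A. M. Polyakov, Phys. Lett. B **59**, 79 (1975).

[12] OpenAI, *Exponential decay in two-dimensional classical O(n) models*, preprint, github.com/openai/math (2026).

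[13] J. Ding, F. Huang and P. Yang, *Exponential decay for the two-dimensional Heisenberg model*, arXiv:2611.04908.

[14] M. Oshikawa, arXiv:2610.41256.

[15] S. Östlund and M. Granath, arXiv:cond-mat/0507242.

[16] B. Kumar, arXiv:0807.0972.

[17] NIST Digital Library of Mathematical Functions, Eq. 22.11.13.

[18] R. Kotecký and D. Preiss, Commun. Math. Phys. **103**, 491 (1986).

[19] A. Bakshi, A. Liu, A. Moitra and E. Tang, *High-Temperature Gibbs States are Unentangled and Efficiently Preparable*, arXiv:2403.16850.
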